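\documentclass[a4paper,USenglish,cleveref]{lipics-v2021}
\nolinenumbers
\hideLIPIcs

\newcommand{\TB}{\textsc{Telephone Broadcast}}
\newcommand{\Find}{\textsc{Find}}
\newcommand{\bO}{\mathcal{O}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\price}{price}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\sz}{sz}

\title{Broadcasting Without Structural Restrictions: A $(\log n)^{5/6+o(1)}$-Approximation in Polynomial Time}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Broadcasting Without Structural Restrictions}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Approximation algorithms analysis}
\keywords{Approximation Algorithms, Telephone Broadcast, Packet Routing}

\begin{document}
\maketitle

\begin{abstract}
In \TB, a message held by one vertex of an $n$-vertex graph has to reach all the others, and in every round each vertex that has the message may pass it to one neighbor. The aim is to use as few rounds as possible. For two decades the best approximation ratio achievable in polynomial time has been the $\bO(\log n/\log\log n)$ of Elkin and Kortsarz~[JCSS 2006]. Better ratios have required a restriction on the graph, such as small pathwidth.

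We improve the ratio for all undirected graphs by a power of $\log n$, giving a randomized polynomial-time $(\log n)^{5/6+o(1)}$-approximation algorithm. It builds logarithmically many partial protocols, each of which quickly reaches half of the remaining vertices, and then runs all of them in little more than the time needed for one.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{telephone model}~\cite{HHL88} describes how a message spreads through a connected graph $G$ on $n$ vertices. Initially only a source $s$ is informed. Time proceeds in rounds, and in one round every informed vertex may call one neighbor, which then becomes informed. We write $b(G,s)$ for the least number of rounds after which all vertices can be informed. The number of informed vertices at most doubles per round, so $b(G,s)\ge\log n$. Computing $b(G,s)$ is the \TB\ problem, which is NP-hard~\cite{SCH81}.

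Ravi~\cite{Ravi94} gave the first polylogarithmic approximation, with ratio $\bO(\log^2 n/\log\log n)$, and Bar-Noy, Guha, Naor, and Schieber~\cite{BGNS00} improved this to $\bO(\log n)$. Elkin and Kortsarz~\cite{EK06} then obtained the ratio $\bO(\log n/\log b(G,s))$, which in the worst case is $\bO(\log n/\log\log n)$. Recent papers still report this as the best polynomial-time guarantee for general graphs~\cite{BFV26,BHKS25}.

Subsequent progress has come from restricting the input. Aminian, Kamali, Seyed-Javadi, and Sumedha~\cite{AKSS25} proved that graphs of bounded pathwidth need polynomially many rounds, so that the ratio of~\cite{EK06} is constant on them. Egami et al.~\cite{Egami25} sharpened this lower bound and derived an $\bO(\mathrm{pw})$-approximation for pathwidth $\mathrm{pw}$. Both results exclude the instances on which the general algorithm does badly, namely those with a small optimum, and neither improves its behavior on these instances.

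\subparagraph{Our contribution.}
We give a better polynomial-time algorithm for arbitrary graphs; see \cref{tab:ratios}. To our knowledge, it is the first with ratio $\bO(\log^{1-\varepsilon}n)$ for a fixed $\varepsilon>0$.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, given a connected undirected $n$-vertex graph $G$ and a source $s$, outputs a broadcast protocol. With probability at least $1-1/n$, its number of rounds is at most
\[
(\log n)^{5/6}\cdot 2^{\bO(\sqrt{\log\log n})}\cdot b(G,s).
\]
In particular, the approximation ratio is $\bO(\log^{0.84}n)$.
\end{theorem}

\begin{table}[tbh]
\centering
\begin{tabular}{@{}ll@{}}
\hline
Approximation ratio & Reference\\
\hline
$\bO(\log^2 n/\log\log n)$ & Ravi~\cite{Ravi94}\\
$\bO(\log n)$ & Bar-Noy et al.~\cite{BGNS00}; Elkin and Kortsarz~\cite{EK05}\\
$\bO(\log n/\log\log n)$ & Elkin and Kortsarz~\cite{EK06}\\
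$(\log n)^{5/6+o(1)}$ & \cref{thm:main}\\
\hline
\end{tabular}
\caption{Polynomial-time algorithms for \TB\ on general undirected graphs.}
\label{tab:ratios}
\end{table}

Write $b=b(G,s)$. One step of the algorithm of~\cite{EK06} spends $\bO(b)$ rounds to divide the number of vertices that must be reached by $b$. We aim to divide it by $2^g$ in the same time, where $g\approx\log^{1/6}n$.

To see why this is possible, follow an optimal broadcast tree from a vertex up to the source. Cut the route into about $(\log n)/g$ stretches, in each of which the subtree size grows by a factor $2^{\bO(g)}$. The stretches share $b$ rounds, so a typical one takes few rounds. It is then short and has small degrees, and we can afford to lose a factor $g^{\bO(1)}$ on both counts. The difficulty is to locate such stretches, since they may be far from the vertices they serve. In \cref{sec:clusters} we do so with a recursive search that sparse covers keep polynomial. The search produces \emph{clusters}, which consist of a core of short paths, called links, and of long paths, called legs, that lead to the vertices served.

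Only typical stretches can be treated this way. Accordingly, in \cref{sec:forest} we stack clusters into a forest that reaches just half of any given vertex set. Reaching every vertex takes $\log n$ such forests, and running them one after another would lose everything we have gained. We therefore run them concurrently, which requires two different arguments. For the legs we show in \cref{sec:routing} that congestion polynomial in $b$ costs only a constant factor. For the links we ensure that each forest uses any given vertex in only a constant number of its layers. In \cref{sec:schedule} this lets us spread the total load evenly over time.

\subparagraph{Related work.}
It is NP-hard to approximate \TB\ within a factor $3-\varepsilon$~\cite{EK05}. Kortsarz and Peleg~\cite{KP95} compute protocols with $2b(G,s)+\bO(\sqrt n)$ rounds. The parameterized complexity of the problem is studied in~\cite{BFV26,Egami25,FFG24,Tale25}, and approximation on special classes in~\cite{AKSS25,BHKS25}. For versions in which only some vertices must be informed, see~\cite{HKR24,KS26}.

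Several of our tools are borrowed. \Cref{lem:ek} is the reduction step of Elkin and Kortsarz~\cite{EK06}, which we reprove in the form we need. Packet routing was already applied to broadcasting in~\cite{BGNS00}, and repeated merging into random representatives is common in length-constrained network design; see, e.g.,~\cite{HH24}. The search in \cref{sec:clusters} is a form of recursive greedy~\cite{Charikar99} with the exponential weights of online routing~\cite{AAFPW97}. Kamali and Seyed-Javadi~\cite{KS26} recently combined these two ideas for directed multicast, with running time $n^{\bO(\ell)}$ for recursion depth $\ell$. We need polynomial time at depth $\log^{1/6}n$, and obtain it from sparse covers~\cite{AP90} with a stopping rule in the style of Seymour~\cite{Seymour95} and of Mendel and Naor~\cite{MN07}. Finally, \cref{thm:schedule} adapts the iterated local lemma argument of Leighton, Maggs, and Rao~\cite{LMR94} from paths to trees of bounded branching. Haeupler, Hershkowitz, and Wajc~\cite{HHW21} study the related problem of scheduling simultaneous multicast trees.

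\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $[m]=\{1,\dots,m\}$. The length of a path is its number of edges. For a family of paths, possibly with repetitions, the \emph{load} of a vertex is the number of paths that contain it, and the \emph{congestion} is the maximum load.

A \emph{protocol} lists the calls made in each round. We allow calls to informed vertices and simultaneous calls to the same vertex, since superfluous calls can be deleted at the end. Thus a protocol stays valid if more vertices are informed initially, or if other rounds are inserted into it.

Fix an instance $G=(V,E)$ with source $s$, and put $\lambda=\log n$ and $b=b(G,s)\ge\lambda$. We assume that $n$ exceeds a suitable constant, and use this in numerical estimates without further mention. We also assume that the algorithm knows $b$. To justify this, try every value in $[n]$, cut off each trial after a polynomial number of steps, and return the shortest valid protocol found, or an arbitrary one if there is none.

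For the analysis we fix an optimal protocol. Let $T^*$ be its spanning tree, rooted at $s$, and let $t(v)$ be the round in which it informs $v$. The depth of $T^*$ is at most $b$, and every vertex has at most $b$ children.

\subparagraph{Probabilistic tools.}
If $X$ is a sum of independent $[0,1]$-valued variables with mean $\mu$, then the Chernoff bounds~\cite{DP09} give
\begin{align}
\Pr[X\ge x]&\le 2^{-x} &&\text{for } x\ge 6\mu,\label{eq:upper}\\
\Pr[X<(1-\varepsilon)\mu]&\le e^{-\varepsilon^2\mu/2} &&\text{for } 0<\varepsilon<1.\label{eq:lower}
\end{align}
We also use the algorithmic local lemma of Moser and Tardos~\cite{MT10}. Suppose that polynomially many efficiently testable events are determined by independent variables that can be sampled efficiently. Suppose also that each event has probability at most $p$ and shares variables with at most $d$ others, where $ep(d+1)\le1$. Then an outcome avoiding all events can be found in expected polynomial time.

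\subparagraph{Packet routing.}
Consider packets with prescribed edge-simple paths of length at most $\ell$ in a network, such that every arc lies on at most $c$ paths. A schedule with $\bO(c+\ell)$ steps, in which each arc carries at most one packet per step, exists~\cite{LMR94} and can be found in expected polynomial time~\cite{LMR99}.

\begin{lemma}\label{lem:lmr}
Given paths in $G$ that start at informed vertices and have length at most $\ell$ and congestion at most $c$, we can compute in expected polynomial time a protocol that informs their last vertices in $\bO(c+\ell)$ rounds.
\end{lemma}

\begin{proof}
Replace each vertex $v$ by an arc $(v^-,v^+)$ and each edge $uv$ by the arcs $(u^+,v^-)$ and $(v^+,u^-)$. Schedule one packet along each path, starting at the minus copy of its first vertex. When a packet crosses $(v^-,v^+)$, let $v$ call the next vertex of that path, if there is one.
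\end{proof}

\subparagraph{Two facts on trees.}
A rooted tree of depth $d$ with $p$ leaves can be informed from its root in $d+p$ rounds. Indeed, let each vertex call its children in consecutive rounds. A vertex with $c$ children makes each of them wait at most $c-1$ extra rounds, and these numbers sum to at most $p-1$.

Next, suppose that items are placed on the vertices of a rooted tree, and list them in the depth-first preorder of their vertices. A \emph{block} is a set of consecutive items. Its \emph{territory} is the vertex set of the smallest subtree that carries all its items, except that the territory is empty if this subtree is a single vertex.

\begin{lemma}\label{lem:blocks}
Given pairwise disjoint blocks, a vertex of degree $d$ lies in at most $2d$ of their territories.
\end{lemma}

\begin{proof}
The items below an edge are consecutive, so at most two blocks have items on both sides of the edge. If a vertex lies in the territory of a block, then the block has items on both sides of an edge at that vertex.
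\end{proof}

\section{Routing with Large Congestion}\label{sec:routing}

\Cref{lem:lmr} pays linearly for congestion. In this section we show that, for paths of length $\bO(b)$, it suffices to pay logarithmically. The protocol is allowed to leave the given paths.

\begin{theorem}\label{thm:routing}
Let $I\subseteq V$ contain $s$, and let $R\subseteq V$. Suppose that for every $u\in R$ we are given a path of length at most $2b$ from $I$ to $u$, and that these paths have congestion at most $c$, where $c\ge1$. In expected polynomial time we can compute a protocol that starts from $I$ and informs $R$ in $\bO(b\,(1+\log c/\log b))$ rounds.
\end{theorem}

We need the following step of Elkin and Kortsarz.

\begin{lemma}[following~\cite{EK06}]\label{lem:ek}
Given $R\subseteq V$, we can compute in polynomial time disjoint sets $R_1,\dots,R_m\subseteq R$ of size $b$ with the following property. For any choice of $u_i\in R_i$, a protocol that starts from $\{s,u_1,\dots,u_m\}$ and informs $R$ in $\bO(b)$ rounds can be computed in polynomial time.
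\end{lemma}

\begin{proof}
Start with $P=\{s\}$. While some vertex of $G-P$ has at least $b$ vertices of $R$ within distance $2b$ in $G-P$, take $b$ of them as the next set $R_i$. Join them to that vertex by a tree of shortest paths in $G-P$, and add the vertices of the tree to $P$. Rooted at $u_i$, the tree has depth at most $4b$ and at most $b+1$ leaves. The trees are disjoint, so all of $P$ can be informed in $\bO(b)$ rounds.

Let $H=G-P$ for the final set $P$. Choose a maximal set $M\subseteq R\setminus P$ whose pairwise distances in $H$ exceed $2b$. The balls of radius $b$ in $H$ around the vertices of $M$ are disjoint. For $u\in M$, the path of $T^*$ from $s$ to $u$ has a last vertex in $P$, and the child of that vertex on the path lies in the ball around $u$. These children are distinct. Hence the balls can be assigned to adjacent vertices of $P$ so that no vertex gets more than $b$ balls, and a flow computation finds such an assignment. In $b$ rounds we inform a vertex of each ball, and in $b$ more rounds we inform $M$.

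Finally, grow a breadth-first forest in $H$ from $M$ and keep only the paths to $R\setminus P$. By the maximality of $M$, its depth is at most $2b$. Since the first loop has ended, each of its trees has fewer than $b$ leaves. Thus $3b$ further rounds suffice.
\end{proof}

\begin{proof}[Proof of \cref{thm:routing}]
If $c\le3b$, use \cref{lem:lmr}. Otherwise apply \cref{lem:ek}, and choose each $u_i\in R_i$ uniformly and independently. The load of a vertex under the paths to $u_1,\dots,u_m$ is a sum of independent indicators with mean at most $c/b$. By~\eqref{eq:upper}, it exceeds $\max\{6c/b,\,3b\}$ with probability at most $2^{-3b}\le n^{-3}$. We repeat the choice until this happens at no vertex.

The chosen paths have congestion at most $\max\{c/\sqrt b,\,3b\}$. We inform $u_1,\dots,u_m$ recursively, and then inform $R$ in $\bO(b)$ more rounds. The recursion has depth $\bO(1+\log c/\log b)$.
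\end{proof}

Taking $R=V$, shortest paths from $s$, and $c=n$ recovers the ratio $\bO(\lambda/\log b)$ of~\cite{EK06}. Set
\[
g=\lceil\lambda^{1/6}\rceil\qquad\text{and}\qquad K=2^g .
\]
If $b>K^{1/20}$, then this ratio is $\bO(\lambda^{5/6})$ and \cref{thm:main} holds. \emph{For the rest of the paper we therefore assume that $\lambda\le b\le K^{1/20}$.} Note that $K=n^{o(1)}$.

\section{Packing Clusters}\label{sec:clusters}

We now group vertices into clusters of size $K^2$, inside which any one member can inform all the others. The remaining parameters are
\begin{gather*}
L=2g,\qquad Z=2^L=K^2,\qquad
\delta=\Bigl\lceil\frac{b\,g^2}{\lambda\log b}\Bigr\rceil,\qquad
\alpha=8(\lceil\log\lambda\rceil+1),\\
\Delta_0=16L^2\alpha\delta,\qquad
\rho=4\lceil\log\lambda\rceil,\qquad
\Delta=\rho\,(\Delta_0\lceil\log b\rceil+1).
\end{gather*}
The fraction in the definition of $\delta$ is at least $1$, and $g^6=\Theta(\lambda)$. Hence $\delta\log b=\bO(b/g^4)$, and we have
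\begin{equation}\label{eq:params}
\alpha\delta\le\frac bg,\qquad
\Delta=\bO\Bigl(\frac{b\log^2\lambda}{g^2}\Bigr),\qquad
\frac b\delta\le\frac{\lambda\log b}{g^2}.
\end{equation}

\subsection{Fast Clusters}\label{sec:fast}

A \emph{level-$0$ cluster} consists of a vertex called its \emph{member}, a vertex called its \emph{port}, and a path of length at most $b$ between them, called its \emph{leg}. Its \emph{root} is the port.

For $i\in[L]$, a \emph{level-$i$ cluster} consists of two level-$(i-1)$ clusters with no common member, and a path of length at most $\alpha\delta$ between their roots. This path is a \emph{level-$i$ link}; it is omitted if the two roots coincide. The root of the cluster is the root of its first part. A \emph{fast cluster} is a level-$L$ cluster, so it has $Z$ members. Legs and links may intersect arbitrarily.

We compare our packing with structures of the following kind, which will later be cut out of $T^*$.

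\begin{definition}
Let $U,F\subseteq V$. A \emph{witness} for $(U,F)$ consists of
\begin{itemize}
\item a forest in $G-F$ whose trees have depth at most $\delta$ and maximum degree at most $\delta+1$;
\item a set $W\subseteq U$ and, for each $w\in W$, a path $Q_w$ of length at most $b$ from a vertex $e(w)$ of the forest to $w$, such that these paths have congestion at most $b^2$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:fast}
There is a deterministic polynomial-time algorithm that, given $U,F\subseteq V$, finds fast clusters whose member sets are disjoint subsets of $U$, such that the following hold.
\begin{enumerate}
\item The legs have congestion at most $b^4$.
\item The links avoid $F$, and for each $i\in[L]$ the level-$i$ links have congestion at most $\Delta$.
\item For every witness for $(U,F)$, with set $W$ and $f$ trees, the number of vertices of $U$ that are members of no cluster is at most $|U\setminus W|+4LZf+|U|/\lambda$.
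\end{enumerate}
\end{theorem}

\subparagraph{Overview.}
To build a level-$i$ cluster, we build two smaller clusters whose ports lie in a common region of small diameter, and then link them. Distances are measured with weights that grow exponentially with the load. We cannot afford to try every ball as a region, since $L$ levels of recursion would then take time $n^{\Omega(L)}$. Instead we use the following cover, whose sets shrink quickly enough on average.

\begin{lemma}\label{lem:cover}
Let $X$ be a set of at most $n$ points with a metric $d$, where infinite distances are allowed. In polynomial time we can compute nonempty sets $X_1,\dots,X_m\subseteq X$ of diameter at most $\alpha$ such that $\sum_k|X_k|^2\le2|X|^2$, and every nonempty subset of $X$ of diameter at most $4$ is contained in some $X_k$.
\end{lemma}

\begin{proof}
Start with $Y=X$. While $Y\ne\varnothing$, pick $v\in Y$ and let $B_j=\{y\in Y: d(v,y)\le4j\}$. Take the least $j\ge0$ with $|B_{j+1}|^2\le2|X||B_j|$. Output $B_{j+1}$ and delete $B_j$ from $Y$.

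Put $\theta_j=|X|/|B_j|\ge1$. If the test fails at $j$, then $\theta_{j+1}^2<\theta_j/2$. Thus $\theta_j\le n^{2^{-j}}$ up to the stopping index, and a failure requires $\theta_j>2$. The stopping index is therefore at most $\lceil\log\lambda\rceil$, which gives the diameter bound. The deleted sets partition $X$, which gives the bound on the squares. Finally, a set of diameter at most $4$ is contained in the set that is output when the first of its points is deleted.
\end{proof}

\subparagraph{The algorithm.}
We make $\rho$ \emph{passes}. A vertex of $U$ is \emph{used} if it is a member of a cluster built so far, in this pass or an earlier one. Let $x_0(v)$ be the load of $v$ under the legs of the current pass, and let $x_i(v)$ be its load under the level-$i$ links of the current pass. Put $\Lambda=b^2(b+1)$, and for $i\in[L]$ put
\[
\omega_i(v)=\frac1\delta\Bigl(1+\frac1{\Delta_0}\Bigr)^{x_i(v)} .
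\]
For distinct $u,v\notin F$, let $d_i(u,v)$ be the least total $\omega_i$-weight of the vertices of a $u$--$v$ path in $G-F$. With $d_i(v,v)=0$, this is a metric.

For $X\subseteq V\setminus F$, the procedure $\Find(X,i)$ either builds a level-$i$ cluster with all ports in $X$, or fails and changes nothing.
\begin{itemize}
\item If $i=0$, look for a path of length at most $b$ from $X$ to an unused vertex of $U$, all of whose vertices have $x_0<\Lambda$. If there is one, it is the leg of a new level-$0$ cluster. Otherwise fail.
\item If $i\ge1$, apply \cref{lem:cover} to $(X,d_i)$. For $k=1,\dots,m$, call $\Find(X_k,i-1)$ twice in succession. If both calls succeed, join the two roots by a path of least $\omega_i$-weight in $G-F$, unless they coincide, and return the resulting cluster. Otherwise undo the calls and move to the next $k$. If no $k$ works, fail.
\end{itemize}
A pass calls $\Find(V\setminus F,L)$ repeatedly until it fails.

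\begin{proof}[Proof of \cref{thm:fast}]
Within one call of $\Find(V\setminus F,L)$, the sum of $|X|^2$ over the calls at level $i$ is at most $4^{L-i}n^2$, by \cref{lem:cover}. There are therefore $\bO(K^4n^2)$ calls in total, and the running time is polynomial.

Calls below level $i$ do not change $\omega_i$, so each level-$i$ link has weight at most $\alpha$ when it is chosen. It therefore has at most $\alpha\delta$ vertices. Each of them satisfies $(1+1/\Delta_0)^{x_i(v)}\le\alpha\delta\le b$ at that moment, and hence $x_i(v)\le\Delta_0\log b$. Summing over the passes gives the second property. The first holds because $\rho\Lambda\le b^4$.

For the third property, fix a witness and a pass. Let $W'$ be the set of vertices of $W$ that are unused when the pass starts. Place each $w\in W'$ as an item on $e(w)$. In each tree of the witness, cut the list of items into \emph{level-$L$ blocks} of size $4LZ$, discarding fewer than $4LZ$ items. Split each level-$i$ block into two halves, which are the level-$(i-1)$ blocks. A level-$i$ block thus has $4L\cdot2^i$ items.

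The \emph{value} of a block depends on the current state of the algorithm. If $Y$ has level $0$, let
\[
\val(Y)=\sum_{w\in Y}\Bigl(\mathbf 1[w\text{ is unused}]-\sum_{v\in Q_w}\frac{x_0(v)}{\Lambda}\Bigr).
\]
If $Y$ has level $i\ge1$ and halves $Y'$ and $Y''$, let $\price(Y)$ be the sum of $\omega_i(v)-1/\delta$ over the territory of $Y$, and let
\[
\val(Y)=\val(Y')+\val(Y'')-|Y|\cdot\price(Y).
\]
We have $\val(Y)\le|Y|$ at all times, with equality when the pass starts.

\begin{claim}\label{clm:loss}
A successful call $\Find(X,i)$ decreases the value of any block by at most $3\cdot2^i$. The same bound holds for the sum of the values of all level-$L$ blocks.
\end{claim}

\begin{claimproof}
Each value is the size of the block minus a sum of penalties, and a successful call decreases no penalty. So it suffices to bound the total increase of all penalties.

The call uses $2^i$ vertices, which contributes at most $2^i$. Each new leg has at most $b+1$ vertices, each lying on at most $b^2$ paths $Q_w$. The legs therefore contribute at most $2^i$ as well.

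For $j\in[i]$, the call adds at most $2^{i-j}$ links of level $j$, and each increases $\sum_v\omega_j(v)$ by at most $\alpha/\Delta_0$. By \cref{lem:blocks}, a vertex lies in at most $2(\delta+1)\le4\delta$ territories of level $j$. These links contribute at most
\[
2^{i-j}\cdot\frac{\alpha}{\Delta_0}\cdot4\delta\cdot4L\,2^j=\frac{2^i}{L}.
\]
Summing over $j$ completes the proof.
\end{claimproof}

Let $\varphi(i)=(1+3i/2)\,2^i$, so that $\varphi(i)=2\varphi(i-1)+3\cdot2^{i-1}$.

\begin{claim}\label{clm:success}
If a level-$i$ block $Y$ has $\val(Y)\ge\varphi(i)$ and $e(Y)\subseteq X$, then $\Find(X,i)$ succeeds.
\end{claim}

\begin{claimproof}
We use induction on $i$. If $i=0$, then some $w\in Y$ makes a positive contribution to $\val(Y)$. This $w$ is unused, and every vertex of $Q_w$ has $x_0<\Lambda$.

Let $i\ge1$. Since $\val(Y)>0$, we have $\price(Y)<1$. Two distinct vertices of $e(Y)$ are joined within the territory by a path with at most $2\delta+1$ vertices. Its weight is at most $(2\delta+1)/\delta+1\le4$. Hence $e(Y)\subseteq X_k$ for some set $X_k$ of the cover.

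If the procedure has not succeeded before reaching $X_k$, then the state is unchanged. One half of $Y$ has value at least $\varphi(i)/2\ge\varphi(i-1)$, so the first call on $X_k$ succeeds. By \cref{clm:loss}, afterwards $\val(Y)\ge\varphi(i)-3\cdot2^{i-1}=2\varphi(i-1)$. So again one half has value at least $\varphi(i-1)$, and the second call succeeds.
\end{claimproof}

We have $\varphi(L)\le2LZ$. By \cref{clm:success}, every level-$L$ block has lost at least half of its value when the pass ends. By \cref{clm:loss}, the pass has therefore used at least $(|W'|-4LZf)/6$ new vertices.

Let $u$ be the number of unused vertices of $U$ before the pass, and let $u^*=|U\setminus W|+4LZf$. As $|W'|\ge u-|U\setminus W|$, the pass uses at least $(u-u^*)/6$ vertices. Each pass thus multiplies the excess over $u^*$ by at most $5/6$. After $\rho$ passes the excess is at most $(5/6)^\rho|U|\le|U|/\lambda$.
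\end{proof}

\subsection{Slow Clusters}\label{sec:slow}

For the vertices that \cref{thm:fast} leaves out we use a cruder structure. A \emph{slow cluster} consists of $Z$ distinct \emph{members}, a \emph{center}, and for each member a \emph{leg} of length at most $2b$ that joins it to the center.

\begin{lemma}\label{lem:slow}
There is a deterministic polynomial-time algorithm that, given $U\subseteq V$, finds slow clusters whose member sets are disjoint subsets of $U$. Their legs have congestion at most $2K^4$, and at most $Z+|U|/K$ vertices of $U$ are members of no cluster.
\end{lemma}

\begin{proof}
Call a vertex \emph{saturated} if it lies on at least $K^4$ of the legs chosen so far. As long as possible, add a slow cluster on unused vertices of $U$ whose legs avoid the saturated vertices. Breadth-first search from each possible center finds one if it exists. The congestion stays below $K^4+Z\le2K^4$, and at most $(2b+1)|U|/K^4$ vertices become saturated.

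Place the remaining vertices of $U$ on $T^*$ and cut them into blocks of size $Z$, discarding fewer than $Z$. The territory of each block contains a saturated vertex, as otherwise the block would give another cluster. By \cref{lem:blocks}, the blocks contain at most $Z\cdot2(b+1)(2b+1)|U|/K^4\le|U|/K$ vertices.
\end{proof}

\section{Reaching Half of the Vertices}\label{sec:forest}

A \emph{cluster forest} consists of a set of vertices called \emph{seeds}, and a rooted forest whose nodes are fast or slow clusters. Each cluster has a distinguished member, its \emph{feeder}. The feeder of a cluster without a parent is a seed, and the feeder of any other cluster is a member of its parent. The cluster forest \emph{covers} its seeds and all members of its clusters. Let $q=200b/\delta$.

\begin{theorem}\label{thm:forest}
Given a nonempty set $A\subseteq V$, we can compute in polynomial time a cluster forest that has the following properties with probability $1-\bO(\lambda/n^2)$.
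\begin{enumerate}
\item It covers at least half of $A$, and it has at most $7K^6$ seeds.
\item Every cluster has at most $Z$ children. Every root-to-leaf path contains at most $\lambda/g$ clusters, of which at most $q$ are slow.
\item For each $i\in[L]$, its level-$i$ links have congestion at most $6\Delta$.
\item The legs of its fast clusters have congestion at most $\lambda b^4$, and the legs of its slow clusters have congestion at most $2\lambda K^4$.
\end{enumerate}
\end{theorem}

\subparagraph{Overview.}
We take nested random samples of $A$ and cluster each sample, so that every cluster can be fed from the next sparser one. The layers are built from the sparsest sample to the densest. A layer six or more steps sparser than the current one occupies so few vertices that the current layer can avoid its links almost for free. This gives the third property, which is what later allows many forests to share the graph.

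\begin{proof}
Let $\mu_j=|A|/K^j$, and let $J\ge0$ be the least integer with $\mu_J\le K^6$. Then $J\le\lambda/g$. If $J=0$, we declare all vertices of $A$ to be seeds. Assume from now on that $J\ge1$, so that $\mu_J>K^5$.

\proofsubparagraph*{The construction.}
Let $U_0=A$, and obtain $U_{j+1}$ from $U_j$ by keeping each vertex independently with probability $1/K$. The seeds are the vertices of $U_J$.

For $j=J-1,\dots,0$ we build \emph{layer $j$} as follows. Let $F_j$ be the set of vertices on the links of those layers among $j+6,j+12,\dots$ that exist. Apply \cref{thm:fast} to $(U_j,F_j)$, and then apply \cref{lem:slow} to the vertices of $U_j$ that are left. Layer $j$ consists of all clusters found.

For a cluster $C$ of layer $j$, which we identify with its member set, define
\[
\cost(C)=\mathbf 1[C\text{ is slow}]+\min_{u\in C\cap U_{j+1}}\cost_{j+1}(u).
\]
Here $\cost_J(u)=0$. For $j+1<J$, the quantity $\cost_{j+1}(u)$ is the cost of the cluster of layer $j+1$ that contains $u$, or $\infty$ if there is none. An empty minimum is $\infty$. We keep the clusters of cost at most $q$. The feeder of a kept cluster is a vertex attaining the minimum. If $j+1<J$, its parent is the cluster of layer $j+1$ that contains the feeder, and this cluster is kept too.

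The clusters of a layer have disjoint member sets, so the second property holds. A vertex lies on links of at most one layer from each residue class modulo $6$, which gives the third. The fourth follows by summing over the layers. It remains to prove the first.

\proofsubparagraph*{Comparison with the optimal tree.}
Let $\sz(v)$ be the number of vertices of $A$ in the subtree of $T^*$ rooted at $v$. Fix $j<J$, and call $v$ \emph{big} if $\sz(v)>K^{j+4}$. The source is big. Subtrees rooted at the same depth are disjoint, so there are at most $(b+1)\mu_j/K^4$ big vertices. A \emph{piece} is the subtree rooted at a non-big child of a big vertex. The pieces are disjoint, and there are at most $b(b+1)\mu_j/K^4$ of them.

For $a\in A$, let $e_j(a)$ be the lowest ancestor of $a$, possibly $a$ itself, with $\sz(e_j(a))>K^j$. Let $Q_{j,a}$ be the path of $T^*$ from $e_j(a)$ to $a$. Every vertex $v$ lies on at most $(b+1)K^j$ of these paths. This is clear if $\sz(v)\le K^j$. Otherwise $v$ lies on $Q_{j,a}$ only if $v=e_j(a)$, and then either $a=v$ or $a$ is below a child $v'$ of $v$ with $\sz(v')\le K^j$.

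Call $a$ \emph{$j$-exceptional} if $e_j(a)$ is big. There are at most $(b+1)^2|A|/K^4\le|A|/K$ such vertices. For any other $a$, the vertex $e_j(a)$ lies in a piece, whose root we denote by $y_j(a)$. Call $a$ \emph{$j$-heavy} if $t(e_j(a))-t(y_j(a))>\delta$, and let $H_j$ be the number of $j$-heavy vertices.

An edge of the path from $s$ to $a$, with lower end $v$, lies between $y_j(a)$ and $e_j(a)$ only if $K^j<\sz(v)\le K^{j+4}$. This holds for at most four values of $j$. Hence the differences $t(e_j(a))-t(y_j(a))$ sum to at most $4b$ over all $j$, and
\begin{equation}\label{eq:heavy}
\sum_{j<J}H_j\le\frac{4b}{\delta}\,|A| .
\end{equation}

\proofsubparagraph*{Two properties of the samples.}
By~\eqref{eq:upper}, for any fixed $D\subseteq A$ and any $j$, with probability at least $1-n^{-3}$ we have
\begin{equation}\label{eq:sample}
|D\cap U_j|\le6|D|/K^j+3\lambda .
\end{equation}
We require this for $D=A$ and all $j\le J$, which gives $|U_j|\le7\mu_j$ and hence the bound on the seeds. For each $j<J$ we also require it for the following $\bO(n)$ sets, none of which depends on the samples: the set of vertices that are $j$-exceptional or $j$-heavy; the intersection of $A$ with each piece; and the set $\{a: v\in Q_{j,a}\}$ for each $v\in V$.

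Second, we require that every cluster $C$ of layer $j$ satisfy
\begin{equation}\label{eq:feeders}
|C\cap U_{j+1}|\ge(1-1/\lambda)K .
\end{equation}
Condition on $U_j$ and on $U_{j+6},U_{j+7},\dots$. This determines layer $j$, because the packing algorithms are deterministic. Under this conditioning the vertices of $U_j$ belong to $U_{j+1}$ independently, each with probability at least $K^{-1}-K^{-6}$. So $|C\cap U_{j+1}|$ has mean at least $K-1$. Since $K\ge\lambda^{20}$, inequality~\eqref{eq:lower} with $\varepsilon=1/(2\lambda)$ shows that~\eqref{eq:feeders} fails with probability at most $n^{-3}$.

All these requirements hold together with probability $1-\bO(\lambda/n^2)$, and we assume that they do.

\begin{claim}\label{clm:fewslow}
Let $n_j$ be the number of vertices of $U_j$ that are members of no fast cluster of layer $j$. Then $\sum_{j<J}n_j/\mu_j\le25b/\delta$.
\end{claim}

\begin{claimproof}
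Fix $j$. Let $W$ consist of the vertices of $U_j$ that are neither $j$-exceptional nor $j$-heavy, and whose piece is disjoint from $F_j$. Consider the forest formed by the paths of $T^*$ from $y_j(a)$ to $e_j(a)$, for $a\in W$. In its tree with root $y$, all reception times lie between $t(y)$ and $t(y)+\delta$. So the tree has depth at most $\delta$, and each vertex has at most $\delta$ children. By~\eqref{eq:sample}, the paths $Q_{j,a}$ with $a\in W$ have congestion at most $6(b+1)+3\lambda\le b^2$.

We thus have a witness for $(U_j,F_j)$. It has at most one tree per piece, so its number $f$ of trees satisfies $4LZf\le4Lb(b+1)\mu_j/K^2\le\mu_j/K$.

Layer $j'$ has at most $|U_{j'}|$ links, each with at most $b+1$ vertices. Hence $|F_j|\le8b\mu_j/K^6$. Each vertex of $F_j$ meets at most one piece, and by~\eqref{eq:sample} a piece contains at most $7K^4$ vertices of $U_j$. So $F_j$ excludes at most $56b\mu_j/K^2\le\mu_j/K$ vertices from $W$. Applying~\eqref{eq:sample} to the exceptional and heavy vertices, we get
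\[
|U_j\setminus W|\le6H_j/K^j+\bO(\mu_j/K).
\]
Now \cref{thm:fast} gives $n_j\le6H_j/K^j+8\mu_j/\lambda$. By~\eqref{eq:heavy}, the sum in the claim is at most $24b/\delta+8J/\lambda\le25b/\delta$.
\end{claimproof}

\proofsubparagraph*{Most vertices are covered.}
With the layers fixed, consider the following random walk. Choose $u_0\in A$ uniformly. For $j<J$, if $u_j$ is a member of a cluster $C$ of layer $j$, then the walk \emph{visits} $C$ and chooses $u_{j+1}$ uniformly from $C\cap U_{j+1}$. Otherwise the walk is \emph{stuck}.

A cluster has $K^2$ members. By~\eqref{eq:feeders} and induction on $j$, every $u\in U_j$ satisfies
\[
\Pr[u_j=u]\le\frac{(1-1/\lambda)^{-j}}{\mu_j}\le\frac{2}{\mu_j}.
\]
By \cref{lem:slow}, at most $Z+7\mu_j/K\le8\mu_j/K$ vertices of $U_j$ are members of no cluster of layer $j$. So the walk gets stuck with probability at most $16J/K\le1/4$. By \cref{clm:fewslow}, it visits at most $50b/\delta$ slow clusters in expectation. It therefore visits more than $q$ of them with probability at most $1/4$.

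If neither event occurs, then $u_0$ is a member of a cluster of cost at most $q$, and is covered. Since $u_0$ is uniform, at least half of $A$ is covered.
\end{proof}

\section{Running All Forests Together}\label{sec:schedule}

\subsection{Scheduling Trees of Jobs}

We first treat the scheduling problem abstractly. Fix integers $\gamma\ge1$ and $r\ge2$ with $2^\gamma\ge44r$. A \emph{job forest} is a rooted forest of jobs, in which each job puts a nonnegative load on each of a set of resources. A job \emph{uses} the resources on which its load is positive. We require that
\begin{itemize}
\item every job has at most $2^\gamma$ children and uses at most $2^\gamma$ resources;
\item every resource is used by at most $2^\gamma$ jobs;
\item every tree puts a total load of at most $1$ on every resource.
\end{itemize}
The \emph{height} of a job forest is the largest number of jobs on a root-to-leaf path. A \emph{schedule} assigns the jobs to phases so that every job comes strictly after its parent.

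\begin{theorem}\label{thm:schedule}
Let $\eta=2\gamma r$, and let $h=8r^k$ for an integer $k\ge0$. Suppose that a job forest has height at most $h$ and puts a total load of at most $\eta h$ on every resource. Then it has a schedule with at most $16^kh$ phases in which every resource has load at most $8\eta$ in every phase. The schedule can be found in expected time polynomial in $h$ and the size of the forest.
\end{theorem}

\begin{proof}
We use induction on $k$. For $k=0$, assign the jobs to phases according to their depth.

Let $k\ge1$. Give each tree an independent uniform delay in $\{0,\dots,h-1\}$. The provisional time of a job is its depth plus the delay of its tree. Cut the times $0,\dots,2h-1$ into $16r$ \emph{frames} of length $h/(8r)$. A job falls into a given frame with probability at most $1/(8r)$.

The load on a given resource in a given frame is a sum of independent $[0,1]$-valued variables, one per tree, with mean at most $\eta h/(8r)$. Consider the event that it is at least $\eta h/r$. By~\eqref{eq:upper}, this event has probability at most $2^{-\eta h/r}=2^{-2\gamma h}$.

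The event depends on the delays of at most $2^\gamma$ trees. Each tree has at most $2^{\gamma h}$ jobs, and so uses at most $2^{\gamma(h+1)}$ resources. The event thus shares variables with at most $16r\cdot2^{\gamma(h+2)}$ events, itself included. Since
\[
e\cdot2^{-2\gamma h}\cdot16r\cdot2^{\gamma(h+2)}\le2^{\gamma(3-h)}\le1,
\]
the local lemma provides delays that avoid all these events.

The jobs in each frame now form a job forest of height at most $h/r$, with total load at most $\eta h/r$ on every resource. Schedule each frame by induction, and concatenate the schedules. A parent never lies in a later frame than its child, so the result is a schedule. It has at most $16r\cdot16^{k-1}h/r=16^kh$ phases. At each depth of the recursion the subproblems partition the jobs, so the expected running time is polynomial.
\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of \cref{thm:main}]
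Apply \cref{thm:forest} to $A=V$, then to the set of vertices not yet covered, and so on. With probability $1-\bO(\lambda^2/n^2)$, we obtain $N\le\lambda+1$ cluster forests that have the stated properties and together cover $V$.

There are at most $7K^6N\le K^7$ seeds in total. We begin by informing all of them, applying \cref{thm:routing} to shortest paths from $s$. This takes $\bO(bg)$ rounds.

\proofsubparagraph*{Assigning clusters to phases.}
Let $m=\lceil g/\log b\rceil\le2g/\log b$. We turn the $N$ cluster forests into one job forest. A fast cluster becomes one job. A slow cluster becomes a path of $2m$ jobs that use no resources, and its children are attached to the last of them.

The resources are the pairs $(v,i)\in V\times[L]$. The load of a fast cluster on $(v,i)$ is the number of its level-$i$ links through $v$, divided by $6\Delta$. By \cref{thm:forest}, each cluster forest puts a load of at most $1$ on each resource. Hence so does each tree, and the total load is at most $N$.

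Take $\gamma=3g$ and $r=2^{\lceil\sqrt{\log\lambda}\rceil}$. A job has at most $Z$ children and uses at most $Z(b+1)$ resources, and a resource is used by at most $6\Delta N$ jobs. Each of these numbers, as well as $44r$, is at most $K^3=2^\gamma$. By~\eqref{eq:params}, the height is at most
\[
\frac\lambda g+2mq\le\frac\lambda g+\frac{4g}{\log b}\cdot\frac{200\lambda\log b}{g^2}=\frac{801\lambda}{g}.
\]
Let $k$ be the least integer with $h=8r^k\ge801\lambda/g$. Then $h=\bO(r\lambda/g)$ and $k=\bO(\sqrt{\log\lambda})$. Moreover, $\eta=6gr$ satisfies $\eta h\ge N$. \Cref{thm:schedule} therefore gives a schedule with
\begin{equation}\label{eq:phases}
16^kh=2^{\bO(\sqrt{\log\lambda})}\cdot\lambda/g
\end{equation}
phases. For each $i$, the level-$i$ links of the fast clusters in any one phase have congestion at most
\begin{equation}\label{eq:linkload}
8\eta\cdot6\Delta=\bO\bigl(r\log^2\lambda\cdot b/g\bigr),
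\end{equation}
again by~\eqref{eq:params}.

We now implement the phases so that all members of a cluster are informed by the end of the phase of its last job. By induction over the phases, the feeder of every cluster is then informed before the phase of its first job begins.

\proofsubparagraph*{Fast clusters.}
The fast clusters of a phase are executed together, in three stages.
\begin{enumerate}
\item We inform the port of each feeder. The feeders' legs have congestion at most $N\lambda b^4\le b^7$, so this takes $\bO(b)$ rounds by \cref{thm:routing}.
\item We inform all ports in $2L$ steps. For $i=1,\dots,L$, at most one level-$i$ link per cluster is used to inform the root of the level-$i$ part that contains the feeder. The root of each cluster is then informed. Next, for $i=L,\dots,1$, all level-$i$ links are used to inform the roots of all level-$(i-1)$ parts. Each step uses paths of length at most $\alpha\delta\le b/g$, with congestion bounded by~\eqref{eq:linkload}. By \cref{lem:lmr}, the $2L=4g$ steps take $\bO(br\log^2\lambda)$ rounds in total.
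\item We inform all members from the ports. As in the first stage, this takes $\bO(b)$ rounds.
\end{enumerate}

\proofsubparagraph*{Slow clusters.}
Group the phases into \emph{periods} of $m$ consecutive phases. The slow clusters whose first job falls into a given period are executed together during the next period. Their feeders are informed by then, and their legs have congestion at most $2N\lambda K^4\le K^5$.

We apply \cref{thm:routing} twice, first to inform the centers from the feeders and then to inform the members from the centers. This takes $\bO(b(1+g/\log b))=\bO(bm)$ rounds. We cut these rounds into $m$ slices of $\bO(b)$ rounds, and append one slice to each phase of the period.

A slow cluster whose first job is in phase $p$ is finished by the end of phase $p+2m-1$. Its last job cannot be in an earlier phase than that, as required.

\proofsubparagraph*{The total.}
Every vertex is a seed or a member of a cluster, so the protocol informs all of $V$. Each phase takes $\bO(br\log^2\lambda)$ rounds. By~\eqref{eq:phases}, the total number of rounds is
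\[
\bO(bg)+2^{\bO(\sqrt{\log\lambda})}\cdot\frac\lambda g\cdot b
=\lambda^{5/6}\cdot2^{\bO(\sqrt{\log\lambda})}\cdot b .
\]
The computation takes expected polynomial time. Cutting it off after a sufficiently large polynomial number of steps adds at most $1/(2n)$ to the failure probability, which is then at most $1/n$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that \TB\ can be approximated in polynomial time within $(\log n)^{5/6+o(1)}$ on every undirected graph. The improvement is asymptotic, and we have made no attempt to control the constants. We close with three questions.

First, how far can the exponent be lowered in polynomial time? Ours comes from a trade-off in the choice of $\delta$. A small $\delta$ creates many slow clusters, which cost about $(b/\delta)\,g/\log b$ phases. A large $\delta$ increases the total load of the links, which is about $\lambda g^3\delta\log b$ and needs that many rounds. Keeping both within a total of $b\lambda/g$ rounds forces $g^6\lesssim\lambda$. A version of \cref{thm:fast} that loses fewer factors of $g$ is therefore a natural next target.

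Second, can the algorithm be derandomized? The samples in \cref{sec:forest} have to be representative of an unknown optimal tree, so the method of conditional expectations does not apply directly.

Finally, the algorithm of Elkin and Kortsarz also solves the multicast problem, with a ratio that depends only on the number $k$ of vertices to be informed. Is there a polynomial-time $\bO(\log^{1-\varepsilon}k)$-approximation for that problem?

\end{document}
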